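\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Density of Uniform Localization]{Limit-Periodic Schr\"odinger Operators on $\Z^d$: Density of Uniform Localization}
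\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on $\ell^2(\Z^d)$ whose potentials are sampled along a minimal action by translations on a Cantor group. Some continuous sampling function produces uniformly localized eigenfunctions if and only if the action is free. For free actions and $d \le 2$, such sampling functions are dense, and the localization constants do not depend on the phase. For $d \ge 4$, density always fails, the obstruction being a second Chern number. Density for $d=3$ is left open.
\end{abstract}

\maketitle

\section{Introduction}

Uniform localization of eigenfunctions is the strongest of the usual forms of Anderson localization, and examples are scarce. Damanik and Gan \cite{dg4} constructed, in every dimension, a family of limit-periodic Schr\"odinger operators that has this property. Their hull is specially chosen and their coupling constant is large. Here we determine which hulls allow uniform localization, and we ask whether it can be produced by an arbitrarily small perturbation of any given potential. The answer turns out to depend on the dimension.

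We first fix the setting. Throughout, $|\cdot|$ is the maximum norm on $\R^d$.

\begin{definition}
{\rm (a)} A \emph{Cantor group} is a compact metrizable Abelian group $\Omega$ that is infinite and totally disconnected. Its identity is denoted by $\om_e$.

{\rm (b)} Elements $\alpha_1,\dots,\alpha_d \in \Omega$ define a \emph{$\Z^d$ action by translations}, $T^n\om = \om + \sum_j n_j\alpha_j$. It is \emph{minimal} if its orbits are dense, and \emph{free} if $T^n \ne \mathrm{id}$ for all $n \neq 0$.
\end{definition}

For $d=1$, minimality implies freeness. Given a bounded $V : \Z^d \to \R$, let
$$
H_V = \Delta + V, \qquad (\Delta u)(n) = \sum_{|l|_1 = 1} u(n+l).
$$
A sampling function $f \in C(\Omega,\R)$ defines the limit-periodic potentials $V_\om(n) = f(T^n\om)$ and the operators $H_\om = H_{V_\om}$ on $\ell^2(\Z^d)$.

\begin{definition}
The operator $H_V$ has \emph{ULE} if there are $C,r > 0$, an orthonormal basis $\{\varphi_a\}$ of eigenfunctions, and sites $x_a$ such that $|\varphi_a(n)| \le Ce^{-r|n-x_a|}$ for all $a$ and $n$.
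\end{definition}

This notion is due to del Rio, Jitomirskaya, Last and Simon \cite{dj}. It implies uniform dynamical localization,
\begin{equation}\label{e.udl}
\sup_{t \in \R} |\langle \delta_n, e^{-itH_V}\delta_m\rangle| \le C'e^{-r'|n-m|},
\end{equation}
with $C', r'>0$ depending only on $C,r,d$.

The first limit-periodic examples were found by P\"oschel \cite{p}, using a KAM scheme at large coupling. Damanik and Gan used his theorem to obtain ULE throughout the hull, first for $d=1$ under a growth condition on $\Omega$ \cite{dg3}, and then for particular groups in every dimension \cite{dg4}. Chulaevsky \cite{c} proved ULE, also at large coupling, for potentials given by Haar expansions on a torus. Han \cite{h} showed that ULE on a set of phases of positive measure forces phase-independent constants.

In dimension one, weaker properties are known to be dense. Avila \cite{a} proved this for positivity of the Lyapunov exponent. Damanik and Gorodetski \cite{dgo} proved it for pure point spectrum, a question raised in \cite[Problem~1]{dg3}. Avila and Damanik \cite{ad} recently showed that pure point spectrum is generic in $\ell^\infty(\Z)$. In dimension two, pure point spectrum for independent uniformly distributed potentials of any strength is announced in \cite{oa}. None of these results gives ULE. To our knowledge, it was not known whether a limit-periodic potential of arbitrarily small norm can have ULE, nor whether pure point spectrum is dense among limit-periodic potentials on $\Z^2$.

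We prove the following.

\begin{theorem}\label{thm:main}
Let $T$ be a minimal $\Z^d$ action by translations on a Cantor group $\Omega$. Let $\mathcal U$ be the set of $f \in C(\Omega,\R)$ for which every $H_\om$ has ULE, and hence satisfies \eqref{e.udl}, with $\om$-independent constants.

{\rm (a)} $\mathcal U$ is non-empty if and only if $T$ is free.

{\rm (b)} If $T$ is free and $d \le 2$, then $\mathcal U$ is dense in $C(\Omega,\R)$.

{\rm (c)} If $d \ge 4$, there is a non-empty open set of $f \in C(\Omega,\R)$ for which no $H_\om$ has ULE.
\end{theorem}

\begin{coro}\label{c.main}
Potentials with ULE are dense in the space of all limit-periodic potentials on $\Z^d$ if $d \le 2$, and they are not dense if $d \ge 4$. In every dimension, there are limit-periodic potentials of arbitrarily small sup norm with ULE.
\end{coro}

We do not know whether $\mathcal U$ is dense for free actions of $\Z^3$. The invariant behind (c) is not available there. On the other hand, our proof of (b) needs non-touching Floquet bands, and in dimension three band touchings can be stable.

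The idea behind (b) is as follows. We approximate the given potential by a periodic one whose bands are narrow and do not touch (Section~\ref{sec:bands}). We then add a small, slowly varying zigzag potential. Energy conservation confines a particle to a neighborhood of a level line of the zigzag, and Bloch oscillations on the linear pieces keep it from following that line (Section~\ref{sec:barriers}). This provides the initial scale for a multiscale construction (Section~\ref{sec:criterion}). The obstructions in (a) and (c) are the subject of Section~\ref{sec:obstruction}, and Section~\ref{sec:proof} completes the proof. Earlier work on which the individual steps draw is credited where it is used.

\section{Cantor Groups and Periodic Potentials}\label{sec:cantor}

Fix a decreasing sequence of open subgroups $\Omega_l \subset \Omega$ forming a neighborhood basis of $\om_e$, and put
$$
\Gamma_l = \{ n \in \Z^d : T^n\om_e \in \Omega_l\}.
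$$
For a lattice $\Gamma$, let $\Gamma^* = \{\xi \in \R^d : \xi\cdot n \in \Z \text{ for all } n \in \Gamma\}$. Part (a) of the next lemma is standard; compare \cite{a,dg4}.

\begin{lemma}\label{l.lattices}
{\rm (a)} The map $f \mapsto V_{\om_e}$ is an isometry. It sends the functions that are constant on the cosets of $\Omega_l$ onto the $\Gamma_l$-periodic potentials. For such a function, each $V_\om$ is a translate of $V_{\om_e}$. As $l$ varies, these functions are dense in $C(\Omega,\R)$.

{\rm (b)} If $T$ is free, then as $l \to \infty$ the length of the shortest non-zero vector of $\Gamma_l$ tends to infinity, and $\sup_{\xi \in \R^d} \dist(\xi,\Gamma_l^*) \to 0$.
\end{lemma}

\begin{proof}
By minimality, $n \mapsto T^n\om_e$ has dense range and induces an isomorphism $\Z^d/\Gamma_l \cong \Omega/\Omega_l$. Together with uniform continuity, this gives (a). If $T$ is free, then $\bigcap_l \Gamma_l = \{0\}$, which is the first claim in (b). It also shows that no non-trivial character of $\R^d/\Z^d$ vanishes on the increasing union $\bigcup_l \Gamma_l^*/\Z^d$. This union is therefore dense, and compactness gives the second claim.
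\end{proof}

Let $B_L(x) = \{n \in \Z^d : |n-x| \le L\}$, and let $\Sigma_L(V,x)$ be the spectrum of the restriction of $H_V$ to $B_L(x)$. We will look for periodic potentials with the following two properties.

\begin{definition}
{\rm (a)} $V$ is \emph{$(L,s)$-separated} if $\dist(\Sigma_L(V,x),\Sigma_L(V,x')) \ge s$ whenever $4L < |x-x'| \le 20L^2$.

{\rm (b)} $V$ is \emph{$L$-screened at $x$} if for every $E \in \R$ with $\dist(E,\Sigma_L(V,x)) \ge \frac14 L^{-20d}$ there is a vector $u$, supported in $B_L(x)$, with
$$
\|u\|_1 \le L^{21d}, \qquad \|(H_V - E)u - \delta_x\|_1 \le \tfrac14 .
$$
\end{definition}

\section{Construction of Periodic Potentials with Simple Bands}\label{sec:bands}

Let $V$ be $\Gamma$-periodic, $G = \Z^d/\Gamma$, and $N = |G|$. For $z \in (\C\setminus\{0\})^d$ consider the Floquet matrix on $\C^G$,
$$
H(z) = \sum_{i=1}^d (z_iS_i + z_i^{-1}S_i^{-1}) + V, \qquad (S_i\psi)(n) = \psi(n+e_i).
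$$
Its transpose is $H(z^{-1})$. The \emph{bands} of $V$ are the eigenvalues $\lambda_1(k) \le \dots \le \lambda_N(k)$ of $H(e^{ik})$, $k \in \R^d$. They are $2\pi\Gamma^*$-periodic, and $|\lambda_a(k) - \lambda_a(k')| \le 2|k-k'|_1$. We call them \emph{simple} if they are distinct for every $k$. We call $V$ \emph{generic} if its $N$ values are algebraically independent over $\Q$.

\begin{prop}\label{p.simple}
Suppose $d \le 2$, $T$ is free, and $w>0$. For all large $l$, every generic $\Gamma_l$-periodic potential has simple bands, each of oscillation at most $w$.
\end{prop}

We prove this by examining the complex Bloch variety at infinity, in the spirit of \cite{gkt}. Say that $(z,E)$ is \emph{nodal at $y \in G$} if both $H(z)-E$ and its transpose have a non-zero null vector that vanishes at $y$. This property does not involve the value $V(y)$.

\begin{lemma}\label{l.nodal1}
If $d=1$, $N \ge 3$, and $V$ is generic, there are no nodal pairs.
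\end{lemma}

\begin{proof}
Suppose $(z,E)$ is nodal at $0$, with null vectors $\psi$ and $\varphi$. Then $z^n\psi(n)$ and $z^{-n}\varphi(n)$ solve $H_V\Psi = E\Psi$ on $\Z$ and vanish at $0$. They are therefore proportional, so $z^N = \pm1$. The solution with $\Psi(0)=0$ and $\Psi(1)=1$ thus has $\Psi(N) = 0$ and $\Psi(N-1) = \mp1$. Now $\Psi(N-1)$ is a monic polynomial in $E$ of degree $N-2 \ge 1$ over the field $\Q(V(1),\dots,V(N-2))$. So $E$ and $\Psi(N-2)$ are algebraic over this field. The equation at $N-1$ shows that $V(N-1)$ is algebraic over it too, a contradiction.
\end{proof}

For a character $\chi$ of $G$, write $\chi_i = \chi(e_i)$.

\begin{lemma}\label{l.nodal2}
Suppose $d=2$, $V$ is generic, and $G$ has a character with $\chi_1^4 \neq 1$ and $\chi_2^4 \ne 1$. Then the energies $E \in \C$ of nodal pairs form a bounded set.
\end{lemma}

\begin{proof}
Suppose there is a sequence of pairs $(z,E)$, nodal at $0$, with $E \to \infty$. We pass to subsequences freely. After applying a symmetry of $\Z^2$, we may assume $|z_1| \ge |z_2| \ge 1$. Then $z_1 \to \infty$. Each character $\chi$ is an eigenvector of $H(z) - V - E$, with eigenvalue
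$$
p(\chi) = z_1\chi_1 + z_2\chi_2 - E + O(1).
$$
We may assume that each $p(\chi)$ either converges or tends to infinity. Let $\cX$ be the set of characters for which it converges, let $P$ be the orthogonal projection onto their span, and let $M = \lim P(H(z)-E)P$, acting on $\ran P$. Limits of normalized null vectors of $H(z)-E$, or of its adjoint, lie in $\ran P$. Hence both $M$ and $M^*$ have a non-zero null vector vanishing at $0$. In particular, $|\cX| \ge 2$.

\smallskip
\emph{Case 1: $\chi_1$ is not constant on $\cX$.} Then $z_2/z_1 \to a \neq 0$ and $E/z_1 \to b$, where $\chi_1 + a\chi_2 = b$ on $\cX$. If $b = 0$, then $p(\chi) = \chi_1(z_1 - z_2/a) - E + O(1)$ on $\cX$. Using two values of $\chi_1$, we find that $E$ is bounded, which is false. So $b \ne 0$.

For $\chi\in\cX$, the number $\chi_1$ determines $\chi_2$, and it lies on the two distinct circles $|\zeta| = 1$ and $|\zeta - b| = |a|$. Hence $\cX = \{\chi,\chi'\}$. The character $\theta = \chi/\chi'$ has $\theta_1,\theta_2 \neq 1$, and $(\theta_1,\theta_2) \ne (-1,-1)$ because $b \neq 0$. Thus $\theta \neq \bar\theta$. In the basis $\chi,\chi'$, the off-diagonal entries of $M$ are the Fourier coefficients $\hat V(\theta)$ and $\hat V(\bar\theta)$. The vector $(1,-1)$ is annihilated by both $M$ and $M^*$, so $\hat V(\theta) = \hat V(\bar\theta)$. This contradicts genericity.

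\smallskip
\emph{Case 2: $\chi_1$ is constant on $\cX$.} Then $z_2$ is bounded, say $z_2 \to \zeta \neq 0$. After conjugation by a character, we have $\cX = \{\chi : \chi_1 = 1\}$ and $E = z_1 + O(1)$. So $P$ averages over the cosets of $\langle e_1\rangle$. On the cyclic group $G/\langle e_1\rangle$ of order $|\cX|$, we get
$$
M = \zeta S_2 + \zeta^{-1}S_2^{-1} + v - E', \qquad v = PV,
$$
for some $E'$. Since $v$ is generic, Lemma~\ref{l.nodal1} rules out $|\cX| \ge 3$.

It remains to treat $|\cX| = 2$. Let $G_0 \ni 0$ and $G_1$ be the two cosets, with indicator functions $1_0, 1_1$, and put $V_a = 1_aV$. The value $V(0)$ is irrelevant, so we redefine it to make $v$ constant. Since $M1_1 = 0$, we then have $M = 0$ and $\zeta = \pm i$.

Put $P' = 1-P$ and $c = z_2S_2 + z_2^{-1}S_2^{-1}$. Let $R$ and $R_0$ be the inverses on $\ran P'$ of $P'(H(z)-E)P'$ and $P'(H(z)-E-c)P'$, extended by zero on $\ran P$. The operator $R_0 = z_1^{-1}(S_1-1)^{-1}P' + O(z_1^{-2})$ preserves the two cosets, $c$ exchanges them, and $R = R_0 - R_0cR_0 + O(z_1^{-3})$. So the blocks of $R$ between $G_0$ and $G_1$ are those of
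\begin{equation}\label{e.blocks}
-\zeta z_1^{-2}K + o(z_1^{-2}), \qquad K = (S_1-1)^{-2}(S_2 - S_2^{-1})P'.
\end{equation}
Write the Schur complement $F = P(H(z)-E)P - PVRVP$ as a matrix in the basis $1_0,1_1$. It tends to $M = 0$. A null vector $\psi$ of $H(z)-E$ satisfies $FP\psi = 0$ and $\psi = P\psi - RVP\psi$. If $\psi(0) = 0$, we can normalize $P\psi = a1_0 + 1_1$, and then \eqref{e.blocks} gives $a = O(z_1^{-2})$. Hence $F_{01} = -aF_{00} = o(z_1^{-2})$. The same argument for the transpose gives $F_{10} = o(z_1^{-2})$.

Since $P(H(z)-E)P$ is a symmetric matrix, computing $F_{01}-F_{10}$ from \eqref{e.blocks} now yields
\begin{equation}\label{e.quadratic}
V_0^T(K - K^T)V_1 = 0, \qquad K - K^T = (1+S_1^2)(S_1-1)^{-2}(S_2-S_2^{-1})P'.
\end{equation}
The matrix $K - K^T$ is rational and antisymmetric, and it exchanges the two cosets. It is non-zero by our assumption on $G$. So $V_0^T(K-K^T)V_1$ is a non-zero rational polynomial in $V$. It is unchanged when a constant is added to $V$ on $G_0$, and hence it does not vanish identically on the hyperplane where $v$ is constant. The values $V(n)$, $n \neq 0$, are coordinates on that hyperplane, so \eqref{e.quadratic} contradicts their algebraic independence.
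\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.simple}]
By Lemma~\ref{l.lattices}(b), for large $l$ the bound on the oscillations holds, and so do the assumptions on $G$ in the two lemmas. Suppose $E$ is a multiple eigenvalue of the Hermitian matrix $H(e^{ik})$. Then $(e^{ik},E)$ is nodal at every $y$. For $d=1$ this is impossible, so let $d=2$.

Let $\mathbb K_y$ be the field generated by the values $V(n)$, $n \neq y$. Field automorphisms of $\C$ that fix $\mathbb K_y$ preserve the set of pairs that are nodal at $y$. If $E$ were transcendental over $\mathbb K_y$, they would move it to numbers of arbitrarily large modulus, contrary to Lemma~\ref{l.nodal2}. So $E$ is algebraic over each $\mathbb K_y$.

The rational polynomial relations between $E$ and the values of $V$ form a principal ideal. For each $y$ it contains a non-zero element that does not involve $V(y)$. Its generator therefore involves only $E$, that is, $E$ is an algebraic number. Now take a real $c$ that is transcendental over the field generated by the values of $V$. Then $V+c$ is generic, so $E+c$ is algebraic as well. This is a contradiction.
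\end{proof}

\section{Construction of Barriers}\label{sec:barriers}

In this section $d \le 2$, and $V$ is a fixed $\Gamma$-periodic potential with simple bands. Choose a fundamental domain and let $\gamma(n) \in \Gamma$ label the cell containing $n$. This identifies $\ell^2(\Z^d)$ with $\ell^2(\Gamma;\C^N)$. Let $(\tau_m\psi)(\gamma) = \psi(\gamma-m)$. A \emph{multiplier} is an operator $\sum_{m\in\Gamma} \hat a(m)\tau_m$ with rapidly decaying matrix coefficients. We identify it with its symbol $\sum_m \hat a(m)e^{-ik\cdot m}$, a smooth function on $\R^d/2\pi\Gamma^*$.

The operator $H_V$ is a multiplier. Its symbol is unitarily equivalent to $H(e^{ik})$, and it turns into its complex conjugate when $k$ is replaced by $-k$. So each eigenline bundle has odd curvature and vanishing Chern number, and it is trivial because $d \le 2$; compare \cite{n}. Hence there is a unitary multiplier $W$ with
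$$
W^*H_VW = \lambda := \diag(\lambda_1,\dots,\lambda_N).
$$

We consider families of operators that depend on a large parameter $\Lambda$. Let $b_1,\dots,b_d$ be a basis of $\Gamma$, put $\nabla_iA = \tau_{b_i}A\tau_{-b_i} - A$, and define
$$
|A|_p = \sum_{m\in\Gamma}(1+|m|)^p\sup_\gamma\|A(\gamma,\gamma+m)\|, \qquad
\|A\|_{(p)} = \sum_{|\alpha|_1 \le p}\frac{\Lambda^{|\alpha|_1}}{\alpha!}|\nabla^\alpha A|_p .
$$
A family is \emph{local} if $|A|_p = O(1)$ for all $p$. It belongs to $\cS^j$ if $\|A\|_{(p)} = O(\Lambda^{-j})$ for all $p$. The norms are submultiplicative, by the discrete Leibniz rule. Hence $\cS^j\cS^l \subset \cS^{j+l}$, and for $B \in \cS^j$ with $j \ge 1$ we have $e^{iB} - 1 - iB \in \cS^{2j}$. Moreover,
\begin{equation}\label{e.comm}
[a,\cS^j] \subset \cS^{j+1}, \qquad [U,\cS^j] \subset \cS^{j+1}
\end{equation}
if $a$ is a fixed scalar multiplier and $U$ is a scalar function on $\Gamma$ with all $\nabla_iU \in \cS^1$. Indeed, $[\tau_m,A]\tau_{-m}$ is a sum of $O(|m|)$ translates of the operators $\pm\nabla_iA$, and the kernel of $[U,A]$ is $(U(\gamma) - U(\gamma'))A(\gamma,\gamma')$.

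The next lemma is a lattice version of the adiabatic decoupling of isolated bands \cite{n,pst}.

\begin{lemma}\label{l.normal}
Let $U$ be a real scalar function on $\Gamma$ with all $\nabla_iU \in \cS^1$, and let $M \ge 1$. There is a unitary $\cW \in W + \cS^1$ such that
$$
\cW^*(H_V+U)\cW = \lambda + U + R + R',
$$
where $R \in \cS^1$ is self-adjoint and diagonal in the band index, and $R' \in \cS^M$. If $U$ is affine, then $\cW$, $R$ and $R'$ are multipliers.
\end{lemma}

\begin{proof}
For $M=1$, take $\cW = W$, $R=0$ and $R' = W^*[U,W]$. Suppose we have the statement for $M$. Move the band-diagonal part of $R'$ into $R$. Define a self-adjoint $B \in \cS^M$ by $B_{aa} = 0$ and
$$
B_{ab} = i(\lambda_a - \lambda_b)^{-1}R'_{ab}, \qquad B_{ba} = B_{ab}^* \qquad (a<b).
$$
By \eqref{e.comm}, both $i[\lambda,B] + R'$ and $[U,e^{iB}]$ belong to $\cS^{M+1}$. So $\cW e^{iB}$ works for $M+1$. If $U$ is affine, its commutator with a multiplier is a multiplier, which gives the last claim.
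\end{proof}

\begin{lemma}\label{l.calculus}
Let $F$ be a real function on $\Z^d$ with Lipschitz constant $O(1)$. Let $A$ be local and self-adjoint with $\|A\| \le \beta$, and let $h \in C_c^\infty(\R)$.

{\rm (a)} $h(F+A)$ is local, and $\|h(F+A) - h(F)\| \le C_h\beta$, where $C_h$ depends only on $h$.

{\rm (b)} Suppose that $F \ge \max\supp h + 2\beta$ on $B_r(n)$, or that $F \le \min\supp h - 2\beta$ on $B_r(n)$. Then $\|h(F+A)\delta_n\| = O(r^{-p})$ for every $p$.
\end{lemma}

\begin{proof}
The coordinate functions on $\Z^d$ commute with $F$. By Duhamel's formula, their $p$-fold commutators with $e^{it(F+A)}$ have norm $O((1+|t|)^p)$. Thus
\begin{equation}\label{e.prop}
|\langle\delta_{n'},e^{it(F+A)}\delta_n\rangle| \le C_p(1+|t|)^p(1+|n-n'|)^{-p}.
\end{equation}
Also $\|e^{it(F+A)} - e^{itF}\| \le |t|\beta$. Integrating against $\hat h(t)$ gives (a).

In the first case of (b), let $F' = \max\{F,\max\supp h + 2\beta\}$, so that $h(F'+A) = 0$. The function $F'-F$ is Lipschitz and vanishes on $B_r(n)$. By Duhamel's formula and \eqref{e.prop}, the norm of $(e^{it(F+A)} - e^{it(F'+A)})\delta_n$ is at most $r^{-p}$ times a polynomial in $|t|$. Integrate against $\hat h(t)$ again. The second case is symmetric.
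\end{proof}

The same Fourier representation gives $\|[H,h(Y)]\| \le C_h\|[H,Y]\|$ for the operators considered below. Commutators of unbounded operators are computed on rapidly decaying sequences, which all our operators preserve.

We now define the zigzag. Put $\kappa = 1/100$. Fix a smooth $2$-periodic function $\phi$ such that $|\phi(r) - \dist(r,2\Z)| \le \kappa$ everywhere and $\phi(r) = \dist(r,2\Z)$ when $\dist(r,\Z) \ge \kappa$. Fix a smooth $\vartheta \ge 0$, supported in $(-\kappa,1+\kappa)$, whose integer translates sum to $1$. For $j \in \Z^d$, $y \in \R^d$ and $t \in [0,\kappa]^{\Z^d}$, let
$$
\vartheta_j(y) = \prod_{i=1}^d\vartheta(y_i - j_i), \qquad \Phi_t(y) = \sum_{i=1}^d\phi(y_i) + \sum_{j \in \Z^d} t_j\vartheta_j(y).
$$
Then $|\Phi_t| \le 3$, and all derivatives of $\Phi_t$ are bounded uniformly in $t$. On the cube $\Pi_j = j + [\kappa,1-\kappa]^d$, the function $\Phi_t$ is affine, with gradient $\sigma(j) \in \{\pm1\}^d$. Finally, let $D = \diag(1/\Lambda,\rho/\Lambda)$ if $d=2$. If $d = 1$, let $D = 1/\Lambda$ and $\rho = 1$.

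\begin{prop}\label{p.barrier}
There is an absolute constant $\beta>0$ with the following property. Let $\eps>0$, and suppose that each band of $V$ has oscillation at most $\beta\eps/2$. Then there is $\rho \in (0,1]$ such that the following holds for all large $\Lambda$, with $L = \lceil 10\Lambda/\rho\rceil$. If a potential $V'$ satisfies
\begin{equation}\label{e.model}
|V'(n) - V(n) - \eps\Phi_t(D\gamma(n) + y_*)| \le \Lambda^{-50} \qquad (n \in B_L(x))
\end{equation}
for some $x \in \Z^d$, $y_* \in \R^d$ and $t \in [0,\kappa]^{\Z^d}$, then $V'$ is $L$-screened at $x$.
\end{prop}

\begin{proof}
Put $y(n) = D\gamma(n) + y_*$, $U = \eps\Phi_t(y)$ and $H = H_V + U$. Say that two operators \emph{almost commute} if their commutator has norm $O(\Lambda^{-50})$. All estimates will be uniform in $x$, $y_*$ and $t$. We assume $2\beta \le \kappa$ and fix $\beta$ in Step~4.

\smallskip
\emph{Step 1: An almost conserved version of $U$.} Apply Lemma~\ref{l.normal} with $M = 50$. Let $\bar\lambda$ be the constant diagonal matrix obtained by averaging $\lambda$ over $k$, and put
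$$
K = \eps^{-1}(H - \cW\bar\lambda\cW^*).
$$
Since $\bar\lambda$ commutes with $\lambda+U+R$, the local operator $K$ almost commutes with $H$. Moreover, $\eps K - U \in W(\lambda - \bar\lambda)W^* + \cS^1$. So $\|K - \Phi_t(y)\| \le \beta$ for large $\Lambda$.

\smallskip
\emph{Step 2: Almost conserved positions in a constant field.} For $\sigma \in \{\pm1\}^d$, let $H^\sigma = H_V + \eps\,\sigma\cdot y$. Lemma~\ref{l.normal} gives a unitary multiplier $\cW_\sigma$ with
$$
\cW_\sigma^*H^\sigma\cW_\sigma = \mu + \eps\,\sigma\cdot y + R',
$$
where $\mu \in \lambda + \cS^1$ is a real diagonal multiplier and $R' \in \cS^{50}$. If $d=2$, take $\rho = \sqrt2/q$ with an integer $q \ge 2$. Define self-adjoint diagonal multipliers
$$
A_i = \frac1\eps\sum_{m \in \Gamma\setminus\{0\}}c_i(m)\hat\mu(m)\tau_m, \qquad c_i(m) = \frac{(Dm)_i}{\sigma\cdot Dm}.
$$
The numbers $c_i(m)$ do not depend on $\Lambda$. We claim that $q$ can be chosen so that $\|A_i\| \le \frac34\beta$ for large $\Lambda$. For $d=1$ this bound is clear, since $A_1 = \pm(\mu - \bar\mu)/\eps$.

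Let $d=2$. If $m_1 = 0$ or $\rho|m_2| \le |m_1|/2$, then $|c_i(m)| \le 2$. Otherwise $q \le 3|m_2|$, and
$$
|m_1 \pm \rho m_2| \ge \frac{|q^2m_1^2 - 2m_2^2|}{q(q|m_1| + \sqrt2|m_2|)} \ge \frac{1}{C|m|^3}.
$$
So $|c_i(m)| \le C|m|^4$, uniformly in $q$. As $q \to \infty$, we have $c_1(m) \to \sigma_11_{\{m_1 \neq 0\}}$ and $c_2(m) \to \sigma_21_{\{m_1 = 0\}}$. Replace $\mu$ by $\lambda$ in the definition of $A_i$. By dominated convergence, the symbols of $\eps\sigma_1A_1$ and $\eps\sigma_2A_2$ then converge uniformly to $\lambda - \tilde\lambda$ and $\tilde\lambda - \bar\lambda$, where $\tilde\lambda$ is the average of $\lambda$ in the direction of $k_1$. Both limits have norm at most $\beta\eps/2$. We fix a large $q$. The claim follows because $\mu - \lambda \in \cS^1$.

Since $[y_i,\tau_m] = (Dm)_i\tau_m$, we have $[\eps\,\sigma\cdot y,A_i] = [y_i,\mu]$. So $y_i + A_i$ commutes with $\mu + \eps\,\sigma\cdot y$. Consequently,
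$$
Y_i^\sigma = \cW_\sigma(y_i + A_i)\cW_\sigma^*
$$
almost commutes with $H^\sigma$. The difference $Y_i^\sigma - y_i$ is local, and its norm is at most $\beta$ for large $\Lambda$.

\smallskip
\emph{Step 3: Almost conserved bumps.} Fix a smooth $g : \R \to [0,1]$, supported in $[3\kappa,1-3\kappa]$ and equal to $1$ on $[4\kappa,1-4\kappa]$. For $j \in \Z^d$ and $\sigma = \sigma(j)$, put
\begin{align*}
G_j &= g(Y_1^\sigma - j_1)\,g(Y_2^\sigma - j_2)\,g(Y_1^\sigma - j_1), \\
g_j(y) &= g(y_1-j_1)^2g(y_2-j_2),
\end{align*}
omitting the factors with index $2$ if $d=1$. By Lemma~\ref{l.calculus}(a), the self-adjoint operator $G_j$ is local, and $\|G_j - g_j(y)\| \le C\beta$ with an absolute constant $C$. It almost commutes with $H^\sigma$. We claim that it almost commutes with $H$.

Up to an additive constant, $H - H^\sigma$ is multiplication by a function $U_j$ that vanishes where $y(n) \in \Pi_j$ and is $O(1+r(n))$ elsewhere, with $r(n) = \dist(y(n),\Pi_j)$. Suppose $y(n) \notin \Pi_j$. Then there is an $i$ such that $y_i - j_i$ stays on one side of $(2\kappa,1-2\kappa)$ on a cube around $n$ of radius $c\Lambda(1+r(n))$, with $c>0$ fixed. Lemma~\ref{l.calculus}(b) applies to $g(Y_i^\sigma - j_i)$ at all sites of the concentric cube of half this radius. Since all factors of $G_j$ are local, we obtain
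$$
\|G_j\delta_n\| = O\big(\Lambda^{-p}(1+r(n))^{-p}\big) \qquad \text{for every } p.
$$
Summing over $n$, we see that the Hilbert--Schmidt norms of $G_jU_j$ and of its adjoint are $O(\Lambda^{-50})$. This proves the claim.

\smallskip
\emph{Step 4: An almost conserved cutoff.} Let $y^0 = y(x)$ and $c_0 = \Phi_t(y^0)$. Choose $\theta \in \{\frac14,\frac34\}$ with $\dist(c_0,\theta+\Z) \ge \frac14$. For each $i$, choose $a_i \in [y_i^0 - 4,y_i^0-2]$ and $a_i' \in [y_i^0+2,y_i^0+4]$ at distance $\theta$ from $2\Z$. Let $\cR = \prod_i[a_i,a_i']$, and let $J$ be the set of $j$ for which $j+[0,1]^d$ meets $\partial\cR$. Define
$$
Z = (K-c_0)^2 + \sum_{j \in J}G_j, \qquad \Psi = (\Phi_t - c_0)^2 + \sum_{j \in J}g_j .
$$
Then $Z$ is local and self-adjoint, and it almost commutes with $H$. We have $\|Z - \Psi(y)\| \le C\beta$ with an absolute constant $C$. Fix $\beta$ so that $C\beta \le 10^{-3}$.

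Clearly $\Psi(y^0) = 0$. On the other hand, $\Psi \ge 10^{-2}$ on $\partial\cR$. To see this, take $\eta \in \partial\cR$, say with $\eta_1 \in \{a_1,a_1'\}$. If $d=1$ or $\dist(\eta_2,\Z) \ge 4\kappa$, then $g_j(\eta) = 1$ for some $j \in J$. Otherwise $\Phi_t(\eta)$ is within $6\kappa$ of $\theta+\Z$, so $|\Phi_t(\eta) - c_0| \ge 0.19$. The Lipschitz constant of $\Psi$ is bounded by an absolute constant. Hence $\Psi \le 10^{-3}$ near $y^0$ and $\Psi \ge 9\cdot10^{-3}$ near $\partial\cR$, on neighborhoods of fixed size.

Fix $h \in C_c^\infty(\R)$ with $0 \le h \le 1$, $h = 1$ on $[-1,4\cdot10^{-3}]$, and $\max\supp h \le 7\cdot10^{-3}$. On the spectrum of $Z$, the function $1-h$ agrees with a smooth function of compact support in $[4\cdot10^{-3},\infty)$. Apply Lemma~\ref{l.calculus}(b) with $F = \Psi(y)$ and with $10^{-3}$ in place of $\beta$. It shows that the vector $h(Z)\delta_x - \delta_x$ is $O(\Lambda^{-p})$ for every $p$. The same holds for $h(Z)\delta_n$ whenever $y(n)$ is within $O(1/\Lambda)$ of $\partial\cR$.

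Let $\chi$ be the indicator function of $\{n : y(n) \in \cR\}$. This set is contained in $B_{L/2}(x)$. Put $Q = \chi h(Z)$. We have
$$
[H,Q] = [H,\chi]h(Z) + \chi[H,h(Z)],
$$
and $[H,\chi]$ involves only $O(\Lambda^d)$ sites, all of the kind just described. Using also that $h(Z)$ is local, we obtain $\|Q\| \le 1$ and
\begin{equation}\label{e.Q}
\|[H,Q]\| + \|Q\delta_x - \delta_x\| + \|Q1_{\Z^d\setminus B_L(x)}\| = O(\Lambda^{-50}).
\end{equation}

\smallskip
\emph{Step 5: Screening.} Suppose $\dist(E,\Sigma_L(V',x)) \ge \frac14L^{-20d}$. There is $v$, supported in $B_L(x)$ and with $\|v\| \le 4L^{20d}$, such that $(H_{V'}-E)v = \delta_x + b$. Here $b$ is supported outside $B_L(x)$, and $\|b\| \le 2d\|v\|$. Put $u = Qv$. Then $u$ is supported in $B_L(x)$, and $\|u\|_1 \le L^{21d}$ for large $L$. By \eqref{e.model} and \eqref{e.Q},
$$
\|(H_{V'} - E)u - \delta_x\| = O(\Lambda^{-50}L^{20d}).
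$$
This vector is supported in $B_{L+1}(x)$, and $L = O(\Lambda)$. Its $\ell^1$ norm is therefore $O(\Lambda^{-9})$, which completes the proof.
\end{proof}

\section{A Criterion for Uniform Localization}\label{sec:criterion}

In this section $d$ is arbitrary, and ``large'' means larger than a constant depending only on $d$. The scheme is a deterministic form of the multiscale analysis of von Dreifus and Klein \cite{vdk}. The idea of obtaining ULE by removing all double resonances with a hierarchy of auxiliary random parameters is due to Chulaevsky \cite{c}. We combine Wegner's argument \cite{w} with the Lov\'asz local lemma, which makes any condition on the growth of the periods unnecessary.

The local lemma \cite[Chapter~5]{as} states the following. Suppose finitely many events have probability at most $p$ each, and each is independent of the family of all but at most $q$ of the others. If $ep(q+1) \le 1$, then with positive probability none of them occurs.

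\begin{lemma}\label{l.separate}
Let $L$ be large, let $\Gamma \subset \Z^d$ be a subgroup of finite index with no non-zero vector of length at most $100L^2$, and let $V$ be $\Gamma$-periodic. Let $\{\varrho_j\}$ be a family of non-negative functions with sum $1$ that is permuted by the translations in $\Gamma$. Suppose that each support has diameter at most $L$ and that each site lies in at most $2^d$ supports. Then for every $\eta>0$ there are $\Gamma$-invariant coefficients $t_j \in [0,\eta]$ such that $V + \sum_jt_j\varrho_j$ is $(L,\eta L^{-8d})$-separated.
\end{lemma}

\begin{proof}
Choose the $t_j$ uniformly in $[0,\eta]$, independently for different $\Gamma$-orbits, and put $s = \eta L^{-8d}$. For each pair $(x,x')$ modulo $\Gamma$ with $4L < |x-x'| \le 20L^2$, consider the event that the spectra in $B_L(x)$ and $B_L(x')$ are at distance less than $s$.

The $J \le 2^d|B_L(x)|$ coefficients that affect $B_L(x)$ are independent, and they do not affect $B_L(x')$. Adding $r$ to all of them adds $r$ to each eigenvalue in $B_L(x)$. Every line parallel to $(1,\dots,1)$ that meets $[0,\eta]^J$ enters it through one of $J$ faces. So a given eigenvalue in $B_L(x)$ is within $s$ of a given eigenvalue in $B_L(x')$ with probability at most $2Js/\eta$. Our event thus has probability $O(L^{-5d})$. It shares coefficients with $O(L^{4d})$ other events, so the local lemma applies.
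\end{proof}

\begin{prop}\label{p.criterion}
Suppose $T$ is free and $L$ is large. Let $V$ be $\Gamma_l$-periodic for some $l$, $(L,2L^{-20d})$-separated, and $L$-screened at every site. Then there is $f \in C(\Omega,\R)$ with $\|V_{\om_e} - V\|_\infty \le 4L^{-24d}$ such that every $H_\om$ has pure point spectrum and each of its eigenfunctions obeys
\begin{equation}\label{e.decay}
|\psi(n)| \le e^3\|\psi\|_\infty\exp\Big(-\frac{|n-x_\psi|}{4L+4}\Big),
\end{equation}
where $x_\psi$ is a maximum point of $|\psi|$. In particular, $f \in \mathcal U$.
\end{prop}

\begin{proof}
Put $L_0 = L$, $L_{k+1} = L_k^2$, $s_k = L_k^{-20d}$, and $V^{(0)} = V$. For $k \ge 1$, apply Lemma~\ref{l.separate} to $V^{(k-1)}$ at scale $L_k$, with $\varrho_j = \delta_j$, $\eta = 2L_k^{-12d}$, and a sufficiently small subgroup $\Gamma_{l_k}$. We obtain a $\Gamma_{l_k}$-periodic potential $V^{(k)}$ that is $(L_k,2s_k)$-separated. By Lemma~\ref{l.lattices}, the corresponding sampling functions converge to some $f$, and for every $k \ge 0$ each $V_\om$ is within $4L_k^{-24d}$ of a translate of $V^{(k)}$. Hence $V_\om$ is $(L_k,s_k)$-separated for all $k$.

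Fix $\om$ and $E$. Call $x$ \emph{$k$-resonant} if $\dist(E,\Sigma_{L_k}(V_\om,x)) < s_k/2$. By separation,
\begin{equation}\label{e.nores}
\text{no two $k$-resonant sites satisfy } 4L_k < |x-x'| \le 20L_k^2 .
\end{equation}
Let $m_0 = 1/(L+1)$ and $m_{k+1} = m_k(1-4L_k^{-1/2})$, so that $m_k \ge m_0/2$. We claim that if $x$ is not $k$-resonant and $(H_\om - E)\psi = 0$ on $B_{L_k}(x)$, then
\begin{equation}\label{e.step}
|\psi(x)| \le e^{-m_k(L_k+1)}\max_{B_{L_k+1}(x)}|\psi| .
\end{equation}

For $k=0$, screening provides $u$, supported in $B_L(x)$, with
$$
\|(H_\om - E)u - \delta_x\|_1 \le \tfrac14 + 4L^{-3d} \le e^{-1}.
$$
Pairing this vector with $\psi$ gives \eqref{e.step}.

Assume the claim for $k$, and write $\ell = L_k$, $m = m_k$, $B = B_{\ell^2}(x)$. Suppose that $x$ is not $(k+1)$-resonant, that $(H_\om - E)\psi = 0$ on $B$, and that $|\psi| \le 1$ on $B' = B_{\ell^2+1}(x)$. By \eqref{e.nores}, all $k$-resonant sites of $B$ lie in $B_{4\ell}(z)$ for some $z \in B$. Let $\mu$ be the maximum of $|\psi|$ on $B_{4\ell}(z) \cap B'$. Then
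\begin{equation}\label{e.envelope}
|\psi(n)| \le \max\big\{\mu e^{-m(|n-z|-4\ell)},\,e^{-m(\ell^2-\ell-|n-x|)}\big\} \qquad (n \in B').
\end{equation}
Indeed, this is clear if $n \in B_{4\ell}(z)$ or $|n-x| > \ell^2-\ell$. From any other site with $\psi(n) \neq 0$, the induction hypothesis leads to a site within distance $\ell+1$ at which $|\psi|$ is larger by a factor of at least $e^{m(\ell+1)}$. The right-hand side of \eqref{e.envelope} grows by at most this factor. After finitely many such moves we reach a site where \eqref{e.envelope} is already known.

Let $R = \lceil\ell^{3/2}\rceil$ and $a = \ell^2 - |z-x|$. We show that
\begin{equation}\label{e.mu}
\mu \le e^{-m(a-2R)} .
\end{equation}
This is trivial if $a \le R$. Otherwise $B_{R+1}(z) \subset B$. The vector $(H_\om-E)(1_{B_R(z)}\psi)$ is supported in $B$, and it involves only the values $\psi(n)$ with $|n-z| \in \{R,R+1\}$. The restriction of $H_\om - E$ to $B$ has an inverse of norm at most $2\ell^{40d}$. Hence \eqref{e.envelope} gives
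$$
\mu \le \ell^{41d}\max\big\{\mu e^{-m(R-4\ell)},\,e^{-m(a-\ell-R-1)}\big\}.
$$
Since $mR \ge \ell^{1/2}/4$, we have $\ell^{41d} \le e^{mR/2}$, and \eqref{e.mu} follows. Inserting \eqref{e.mu} into \eqref{e.envelope} at $n=x$, we get
$$
|\psi(x)| \le e^{-m(\ell^2-3R)} \le e^{-m_{k+1}(\ell^2+1)}.
$$
This proves the claim.

Now let $\psi$ solve $(H_\om - E)\psi = 0$ on $\Z^d$, and suppose that $x_0$ is $k$-resonant. If $r = |n-x_0| \in (10L_k,10L_{k+1}]$, then $B_{r/2}(n)$ contains no $k$-resonant site, by \eqref{e.nores}. Iterating \eqref{e.step} until we leave this cube, we find
\begin{equation}\label{e.far}
|\psi(n)| \le e^{-m_0r/4}\max_{B_r(n)}|\psi| .
\end{equation}
If $\psi$ is polynomially bounded and $\psi(x_0) \neq 0$, then \eqref{e.step} forces $x_0$ to be $k$-resonant for all large $k$. So $\psi$ decays exponentially, by \eqref{e.far}. By Schnol's theorem, spectrally almost every energy admits a non-zero polynomially bounded solution \cite[Section~7]{k}. Hence $H_\om$ has pure point spectrum.

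Finally, if $\psi$ is an eigenfunction, then \eqref{e.step} shows that $x_\psi$ is $k$-resonant for \emph{every} $k \ge 0$. So \eqref{e.far} holds with $x_0 = x_\psi$ for all $r > 10L$. This gives \eqref{e.decay}.
\end{proof}

\section{Obstructions to Uniform Localization}\label{sec:obstruction}

It is known that a well-localized basis of a spectral subspace forces its first Chern number to vanish; see \cite{mmp,ls}. For real operators this is no restriction. Starting in dimension four, however, real operators can carry a second Chern number \cite{ki,pr}. We show that this obstructs ULE, and that it occurs for operators of the form $\Delta+V$. The algebraic framework is that of non-commutative Chern numbers \cite{bes,plb}.

Let $\cA$ be the algebra of operators on $\ell^2(\Z^d)$ for which $\sup_n|A(n,n+m)|$ decays faster than any power of $|m|$. Fix a translation-invariant mean on $\ell^\infty(\Z^d)$, and let $\cT(A)$ be the mean of $n \mapsto A(n,n)$. Then $\cT(AB) = \cT(BA)$ on $\cA$. If $X$ is a real linear function on $\Z^d$, then $[X,\cdot]$ preserves $\cA$, and $\cT([X,A]) = 0$.

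\begin{lemma}\label{l.positions}
Suppose $H_V$ has ULE. For every linear function $X$ there is $\tilde X \in X + \cA$, such that these operators commute with each other, with $H_V$, and with those spectral projections of $H_V$ that lie in $\cA$.
\end{lemma}

\begin{proof}
For a suitable $R$, each $\varphi_a$ has at least half of its mass in $B_R(x_a)$. Since $\sum_a|\varphi_a(n)|^2 = 1$, each site equals $x_a$ for at most $2(2R+1)^d$ indices $a$. Define $\tilde X\varphi_a = X(x_a)\varphi_a$. The commutation properties are clear, and
$$
(\tilde X - X)(n,n') = \sum_a(X(x_a) - X(n'))\varphi_a(n)\overline{\varphi_a(n')} = O(e^{-r|n-n'|/2}). \qedhere
$$
\end{proof}

\begin{prop}\label{p.nonfree}
If $V$ is invariant under translation by some $p \in \Z^d\setminus\{0\}$, then $H_V$ does not have ULE.
\end{prop}

\begin{proof}
Suppose it does. Let $X(n) = p\cdot n$, $A = \tilde X - X$ and $q = |p|_1$, and let $\tau_p$ be translation by $p$. Then
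$$
0 = \cT([\tilde X,H_V^q\tau_p]) = (p\cdot p)\,\cT(H_V^q\tau_p) + \cT(H_V^q[A,\tau_p]).
$$
The last term vanishes because $\tau_p$ commutes with $H_V$. But each diagonal entry of $H_V^q\tau_p$ equals the number of shortest lattice paths from $0$ to $p$, which is positive.
\end{proof}

Now let $d \ge 4$, and fix linear functions $X_1,\dots,X_4$. A \emph{connection} for a projection $P \in \cA$ consists of four operators $Y_i \in PX_iP + P\cA P$. We have
$$
[PX_iP,PX_jP] = P\big[[X_i,P],[X_j,P]\big], \qquad [PX_iP,B] = P[X_i,B]P
$$
for $B \in P\cA P$. Hence $F_{ij} = [Y_i,Y_j]$ belongs to $P\cA P$, and we may define
$$
c(P) = \sum_{\pi \in S_4}\sgn(\pi)\,\cT(F_{\pi(1)\pi(2)}F_{\pi(3)\pi(4)}).
$$
If $H_V$ is invertible, let $P_V$ be its negative spectral projection. It lies in $\cA$ by the Combes--Thomas estimate \cite[Section~11]{k}.

\begin{lemma}\label{l.chern}
The number $c(P)$ does not depend on the connection. If $H_V$ is invertible and $c(P_V) \neq 0$, then no $H_{V'}$ with $\|V'-V\|_\infty < \|H_V^{-1}\|^{-1}$ has ULE.
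\end{lemma}

\begin{proof}
For $B \in P\cA P$ we have $\cT(P[X_i,B]P) = -\cT(B[X_i,P]) = 0$, because $P[X_i,P]P = 0$. Hence $\cT([Y_i,B]) = 0$. The derivative of $c(P)$ when the connection is varied in a direction $(A_i)$ is therefore
\begin{multline*}
4\sum_\pi\sgn(\pi)\,\cT([Y_{\pi(1)},A_{\pi(2)}]F_{\pi(3)\pi(4)}) \\
= -4\sum_\pi\sgn(\pi)\,\cT(A_{\pi(2)}[Y_{\pi(1)},F_{\pi(3)\pi(4)}]).
\end{multline*}
This vanishes by the Jacobi identity, which proves the first claim.

Conjugation by an invertible element of $\cA$ maps connections to connections, and so it preserves $c$. Along the segment from $V$ to $V'$, the operators remain invertible. By the Combes--Thomas estimate, their negative projections vary continuously in the Banach algebra with norm $\sum_me^{a|m|}\sup_n|A(n,n+m)|$, for some $a>0$. Nearby projections $P,P'$ in this algebra are conjugate by $P'P + (1-P')(1-P)$. Thus $c(P_{V'}) = c(P_V) \neq 0$.

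If $H_{V'}$ had ULE, Lemma~\ref{l.positions} would give a connection $Y_i = P_{V'}\tilde X_iP_{V'}$ with all $F_{ij} = 0$. This is a contradiction.
\end{proof}

\begin{prop}\label{p.chern}
Let $d \ge 4$, and let $\Gamma \subset \Z^d$ be a subgroup of finite index whose shortest non-zero vector is long enough. There are a $\Gamma$-periodic $V$ and linear functions $X_1,\dots,X_4$ such that $H_V$ is invertible and $c(P_V) \neq 0$.
\end{prop}

\begin{proof}
Consider an invertible self-adjoint operator $A$ that is periodic with respect to a lattice with a chosen basis, and whose symbol on $\mathbb T^d$ is smooth. Let $\nu(A)$ be the integral of the second Chern character of the negative spectral bundle of the symbol, taken over the torus of the first four coordinates. This number is additive under direct sums and stable under small perturbations.

If a diagonal block of $A$ is positive or negative definite, then $A$ is congruent to the direct sum of that block and its Schur complement. So \emph{eliminating} the block, that is, passing to the Schur complement, affects neither invertibility nor $\nu$.

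Take $X_1,\dots,X_4$ to be the first four coordinates with respect to a basis of $\Gamma$. Under the Floquet transform, $P_VX_iP_V$ becomes a constant multiple of a covariant derivative in the direction $k_i$. By the Chern--Weil formula, $c(P_V)$ is a non-zero multiple of $\nu(H_V)$. It thus suffices to achieve $\nu(H_V) \neq 0$.

\smallskip
\emph{Step 1: A model with non-negative entries.} Take a line bundle over $\mathbb T^d$ whose first Chern class is $\mathsf e_1\mathsf e_2 + \mathsf e_3\mathsf e_4$, where the $\mathsf e_i$ are the standard generators of $H^1(\mathbb T^d;\Z)$. Its second Chern character is $\mathsf e_1\mathsf e_2\mathsf e_3\mathsf e_4$. Realize it as the range of a projection $p(k)$, and approximate $1-2p(k)$ by a Hermitian trigonometric polynomial $a(k)$. This is the symbol of an operator of finite range with $\nu = 1$.

Separating real and imaginary parts turns this operator into a real symmetric matrix $A^0$, whose symbol is equivalent to $a(k) \oplus \overline{a(-k)}$. Complex conjugation preserves the second Chern character, and $k \mapsto -k$ preserves the orientation of $\mathbb T^4$. So $\nu(A^0) = 2$. Write $A^0 = A_+ - A_-$, taking positive and negative parts entrywise, and set
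$$
A = \begin{pmatrix} A_+ + sI & A_- + sI \\ A_- + sI & A_+ + sI\end{pmatrix} \cong A^0 \oplus (A_+ + A_- + 2sI).
$$
For large $s$, the second summand is positive definite. So $A$ is an invertible, symmetric, $\Z^d$-periodic matrix of finite range with non-negative entries, and $\nu(A) = 2$. Consider the periodic graph whose vertices $v$ are the indices of $A$, and whose edges are the pairs $e = \{v,v'\}$ with $v \ne v'$ and $A_{vv'}>0$.

\smallskip
\emph{Step 2: Embedding the graph.} Since $d \ge 3$, general position gives a $\Z^d$-periodic polygonal embedding of this graph in $\R^d$. Cut each edge into three arcs, and attach the outer arcs to their vertices. We obtain a compact star for each vertex and a middle arc for each edge. Any two of these sets are at a distance bounded below, except for an arc and the two stars that it joins.

By reduction theory, $\Gamma$ has a basis with $\prod_i|b_i| \le C_d[\Z^d:\Gamma]$. The linear map sending $e_i$ to $b_i$ therefore expands all distances by at least $c_d\min_i|b_i|$. Apply this map to the embedded graph. Let $C_v$ be the set of lattice points within distance $1$ of the image of the star of $v$. For $e = \{v,v'\}$, let $K_e$ be the interior of a shortest lattice path from $C_v$ to $C_{v'}$ among those that stay within distance $1$ of the image of the middle arc. Make these choices $\Gamma$-periodically.

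If $\Gamma$ has no short vectors, the sets $C_v$ and $K_e$ are non-empty, finite, connected and pairwise disjoint. The only adjacencies among them are between $K_e$ and the two sets $C_v$ with $v \in e$.

\smallskip
\emph{Step 3: Choosing the potential.} Let $H'$ be the restriction of $H_V$ to the union of all these sets. On $K_e$, put $V = -t_e$ with $t_e$ large, and eliminate these negative definite blocks. The entries of $(t_e - \Delta_{K_e})^{-1}$ are positive and tend to $0$ as $t_e \to \infty$. So the elimination couples $C_v$ to $C_{v'}$ by a non-zero matrix $J_e$ with non-negative entries, and it changes the diagonal blocks by $o(1)$.

Let $\varphi_v^0$ be the normalized, strictly positive top eigenvector of $\Delta_{C_v}$. For small $\tau>0$, continuity allows us to choose $t_e$, tending to infinity as $\tau \to 0$, such that
$$
\langle\varphi_v^0,J_e\varphi_{v'}^0\rangle = \tau A_{vv'} .
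$$
Positivity then gives $\|J_e\| = O(\tau)$. Before any potential is put on $C_v$, the diagonal block there is $\Delta_{C_v} + o(1)$. It has a simple top eigenvalue $E_v$, uniformly separated from its other eigenvalues, with eigenvector $\varphi_v = \varphi_v^0 + o(1)$. Put $V = \tau A_{vv} - E_v$ on $C_v$.

The resulting operator is uniformly negative definite on the orthogonal complement of the vectors $\varphi_v$, and this complement is coupled to their span by $O(\tau)$. Eliminating it leaves $\tau A + o(\tau)$. So for small $\tau$, the operator $H'$ is invertible and $\nu(H') = 2$.

Finally, put $V = t$ on all remaining sites. For large $t$, eliminating these sites from $H_V$ leaves $H' + O(1/t)$. Hence $H_V$ is invertible and $\nu(H_V) = 2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

(a) If $T$ is not free, then every $V_\om$ has a non-zero period. By Proposition~\ref{p.nonfree}, no $H_\om$ has ULE, whatever $f$ is.

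Suppose $T$ is free. Fix a large $L$, and choose $l$ so that $\Gamma_l$ has no non-zero vector of length at most $100L^2$. Let $V$ be a $\Gamma_l$-periodic potential whose values on distinct cosets differ by at least $t$. Then $V$ is $(L,t-4d)$-separated.

Suppose that $\dist(E,\Sigma_L(V,x)) \ge \frac14L^{-20d}$, and let $G$ be the resolvent at $E$ of the restriction of $H_V$ to $B_L(x)$. For $n \neq x$ in this cube, at least one of $|V(n)-E|$ and $|V(x)-E|$ is at least $t/2$. The equation for $G$ at that site gives $|G(n,x)| \le 4d\|G\|/t$. So for large $t$, the vector $u = G\delta_x$ shows that $V$ is $L$-screened at $x$. Proposition~\ref{p.criterion} now gives $\mathcal U \neq \emptyset$.

\smallskip
(b) Let $f_0 \in C(\Omega,\R)$ and $\eps>0$. By Lemma~\ref{l.lattices} and Proposition~\ref{p.simple}, there are $\Gamma = \Gamma_l$ and a $\Gamma$-periodic $V$ such that $|V(n) - f_0(T^n\om_e)| \le \eps$ for all $n$, and such that the bands of $V$ are simple and have oscillation at most $\beta\eps/2$. Take $\rho$, a large $\Lambda$, and $L$ as in Proposition~\ref{p.barrier}.

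We need to make the zigzag periodic in a way that is compatible with $\Omega$. By Lemma~\ref{l.lattices}(b), we can choose $\Gamma' = \Gamma_{l'} \subset \Gamma$ with no non-zero vector of length at most $100L^2$, and a matrix $D'$ with rows in $2(\Gamma')^*$ and $\|D'-D\| \le \Lambda^{-52}$. Then $D'\Gamma' \subset 2\Z^d$. So the potential $V(n) + \eps\Phi_0(D'\gamma(n))$ is $\Gamma'$-periodic, and the functions $\varrho_j(n) = \vartheta_j(D'\gamma(n))$ satisfy the assumptions of Lemma~\ref{l.separate}. Applying that lemma with $\eta = \kappa\eps$, we find $t \in [0,\kappa]^{\Z^d}$ such that
$$
V'(n) = V(n) + \eps\Phi_t(D'\gamma(n))
$$
is $\Gamma'$-periodic and $(L,\kappa\eps L^{-8d})$-separated. For large $\Lambda$, it is therefore $(L,2L^{-20d})$-separated.

For every $x$, condition \eqref{e.model} holds with $y_* = (D'-D)\gamma(x)$, because $L = O(\Lambda)$. So $V'$ is $L$-screened at every site. Proposition~\ref{p.criterion} yields $f \in \mathcal U$ with
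$$
\|f - f_0\|_\infty \le \eps + 3\eps + 4L^{-24d} \le 5\eps .
$$

\smallskip
(c) If $T$ is not free, we saw in (a) that every $f$ qualifies. If $T$ is free, Proposition~\ref{p.chern} applies to $\Gamma_l$ for large $l$. Let $f_0$ be the sampling function of the resulting potential $V$. If $\|f - f_0\|_\infty < \|H_V^{-1}\|^{-1}$, then each $V_\om$ has a translate that differs from $V$ by less than $\|H_V^{-1}\|^{-1}$. By Lemma~\ref{l.chern}, $H_\om$ does not have ULE. \qed

\begin{proof}[Proof of Corollary~\ref{c.main}]
Let $\Omega$ be the profinite completion of $\Z^d$, with its natural free action. Then $f \mapsto V_{\om_e}$ is an isometry onto the space of all limit-periodic potentials, so the first statement follows from (b) and (c). For the second, take a limit-periodic $v$ on $\Z$ of small norm with ULE, and put $V(n) = v(n_1) + \dots + v(n_d)$. Tensor products of the eigenfunctions of $H_v$ form a uniformly localized orthonormal eigenbasis of $H_V$.
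\end{proof}

\end{document}
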